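\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Surv}{\mathcal S}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Energy decay for waves undamped along a closed geodesic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the damped wave equation on an arbitrary closed surface, when the only undamped trajectory is a non-hyperbolic closed geodesic along which the damping vanishes to a prescribed order, finite or infinite. With no symmetry or non-degeneracy assumption, we decide when solutions decay at a polynomial rate faster than $1/t$, and we find the optimal rate whenever they do. The exponent is given by the order of vanishing and by the singularity, in Arnold's $ADE$ list, of the Hamiltonian generating the Poincar\'e map. It is also the exponent of the probability that a random geodesic escapes absorption. This correspondence fails in dimension four, where we give an example in which rays leave the undamped region exponentially fast and waves decay only logarithmically.
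\end{abstract}

\section{Introduction and main results}
\subsection{Introduction}
Let $(M,g)$ be a closed connected smooth Riemannian manifold and let $0\le b\in L^\infty(M)$. We are interested in the energy $E(t)=\frac12\|\nabla u(t)\|^2+\frac12\|\partial_tu(t)\|^2$ of the solutions of
\begin{equation}\label{dwe}
\partial_t^2u-\Delta u+b\,\partial_tu=0,\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1).
\end{equation}
Let $\omega_b$ be the union of the open sets on which $b$ has a positive essential infimum. We always assume $\omega_b\ne\emptyset$. We say that \eqref{dwe} \emph{decays at rate} $t^{-\alpha}$ if
$$E(t)^{1/2}\le Ct^{-\alpha}\big(\|u_0\|_{H^2}+\|u_1\|_{H^1}\big)$$
for all data and all $t\ge1$. Put $P_\lambda=-\Delta-\lambda^2+i\lambda b$. The Borichev--Tomilov theorem \cite{BT} takes the following form \cite[Proposition 2.4]{AL}.

\begin{proposition}\label{p:BT}
Equation \eqref{dwe} decays at rate $t^{-\alpha}$ if and only if $\|u\|\le C\lambda^{1/\alpha-1}\|P_\lambda u\|$ for all $u\in H^2(M)$ and all large $\lambda$.
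\end{proposition}

The decay is exponential if every geodesic meets $\omega_b$ \cite{RT}, and at least logarithmic in general \cite{Leb}. The simplest intermediate situation is that of one undamped closed geodesic $\Gamma$, with $b\asymp\dist(\cdot,\Gamma)^{2\gamma}$ near $\Gamma$. L\'eautaud and Lerner \cite{LL} found the optimal rate $t^{-1-1/\gamma}$ for product metrics that are flat near $\Gamma$, and raised the question of how the dynamics and the vanishing order combine in general.

Burq and Zuily extended this result to local products \cite{BZ1}. They also proved that the rate $t^{-1/\gamma}$ holds for every metric, and is optimal on the sphere \cite{BZ2}. Other vanishing profiles, again in flat or product geometry, are treated in \cite{Kle,DKP}. Near a hyperbolic geodesic, smooth dampings give a decay faster than any power \cite{Chr,BC}. For rotationally symmetric metrics with a degenerate unstable geodesic, and a damping supported away from it, polynomial rates are obtained in \cite{CSVW} from the resolvent estimates of \cite{CW}; see \cite{CM} for inflection points.

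Here we treat every non-hyperbolic closed geodesic on every surface. We compare the decay rate with a purely classical quantity, the \emph{survival probability}
$$\Surv(t)=\int_{S^*M}\exp\Big(-\int_0^tb\circ\phi_s\,ds\Big)\,d\mu_L,$$
where $\phi_s$ is the geodesic flow and $\mu_L$ is the normalized Liouville measure.

\subsection{Main results}
Let $M$ be a surface, $\Gamma$ a simple closed geodesic of length $L$, and $0<\gamma\le\infty$. We use three assumptions:
\begin{itemize}
\item[(H1)] $b\le C\dist(\cdot,\Gamma)^{2\gamma}$ near $\Gamma$;
\item[(H2)] $b\ge C^{-1}\dist(\cdot,\Gamma)^{2\gamma}$ near $\Gamma$;
\item[(H3)] every geodesic other than $\Gamma$ meets $\omega_b$.
\end{itemize}
For $\gamma=\infty$, (H1) is required for every finite exponent and (H2) is void. This includes dampings that vanish near $\Gamma$.

Suppose that $\Gamma$ is not hyperbolic. In suitable transverse symplectic coordinates $z=(x,\xi)$, the geodesic flow agrees to any order with the flow of an autonomous Hamiltonian $p(z)$, a rotation $R$ preserving $p$ being applied once per turn. The formal series $p$ can be put in one of the following forms (Lemma \ref{l:normal}).
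\begin{itemize}
\item[$\mathsf A$:] $p=\pm(\xi^2+V(x))$, where $V=cx^m+\dots$ vanishes to order $m\in[3,\infty]$. We call this case \emph{stable} if $m$ is finite and even and $c>0$.
\item[$\mathsf D$:] $p=O(|z|^3)$, and either its cubic part has no multiple factor, in which case we set $k=3$; or its cubic part is $c_0x\xi^2$ with $c_0\neq0$, no monomial $x^j\xi$ occurs, and $p(x,0)$ vanishes to order $k\in[4,\infty]$.
\item[$\mathsf E$:] $p=c_0\xi^3+O(|z|^4)$ with $c_0\ne0$. The type is $\mathsf E_6$, $\mathsf E_7$ or $\mathsf E_8$ according as the first of $x^4$, $x^3\xi$, $x^5$ to occur in $p$ is the first, second or third, and $\mathsf E_*$ if none occurs.
\item[$\mathsf O$:] $p=O(|z|^4)$. This includes all irrational elliptic geodesics.
\end{itemize}
Define $\alpha\ge1$ by the following table, taking limits when $m$, $k$ or $\gamma$ is infinite.
\[
\renewcommand{\arraystretch}{1.5}
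\begin{array}{l|l}
\text{type}&\alpha\\\hline
\mathsf A,\ \text{not stable}&\max\big(1+\frac1\gamma,\ \frac{m+2}{m-2}\big)\\
\mathsf A,\ \text{stable}&\max\big(1,\ \min(1+\frac1\gamma,\ \frac{m+2}{4\gamma})\big)\\
\mathsf D&\max\big(\frac1\gamma,\ 1+\frac1{2\gamma},\ \frac{k+1}{k-1}\big)\\
\mathsf E_6,\ \mathsf E_7,\ \mathsf E_8,\ \mathsf E_*&\max\big(\frac1\gamma,\ \frac12+\frac3{4\gamma},\ e\big),\quad e=\frac75,\ \frac54,\ \frac87,\ 1\\
\mathsf O&\max\big(\frac1\gamma,\ 1\big)
\end{array}
\]
We begin with the obstruction.

\begin{theorem}\label{t:lower}
Assume (H1). Then \eqref{dwe} does not decay at rate $t^{-\alpha'}$ for any $\alpha'>\alpha$.
\end{theorem}

Our main result is that this bound is attained.

\begin{theorem}\label{t:main}
Assume (H1)--(H3) and $\alpha>1$. Then \eqref{dwe} decays at rate $t^{-\alpha}$.
\end{theorem}

\begin{theorem}\label{t:classical}
Assume (H1)--(H3). If $\alpha>1$, then $\Surv(t)=t^{-\alpha+o(1)}$. If $\alpha=1$, then $\Surv(t)\ge t^{-1-o(1)}$.
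\end{theorem}

Thus waves decay at a polynomial rate faster than $1/t$ exactly when rays do, and then the exponents agree.

\begin{remark}
In type $\mathsf A$, the flat exponent $1+1/\gamma$ persists if and only if $m\ge4\gamma+2$. For $\gamma=\infty$, one has $\alpha>1$ exactly when $p$ has a simple singularity in Arnold's sense \cite{Arn} which is not an extremum. Then $\alpha=(\mathsf h+2)/(\mathsf h-2)$, where $\mathsf h=m,\,2k,\,12,\,18,\,30$ is the Coxeter number of $A_{m-1}$, $D_{k+1}$, $E_6$, $E_7$, $E_8$.
\end{remark}

\begin{remark}
Every row of the table occurs. Type $\mathsf A$ occurs on surfaces of revolution. For the other types, start from the round metric $a^2ds^2+dy^2$, with $a=\cos y$. Adding $\beta(s)y^j$ to $a$, with $j\ge3$, leaves the terms of $p$ of degree $<j$ unchanged. It changes the term of degree $j$ by a multiple of $\int_0^{2\pi}\beta(s)(x\cos s+\xi\sin s)^jds$, which is an arbitrary form of degree $j$.
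\end{remark}

When $\alpha=1$ we do not determine the optimal rate. The relevant time is then at least of the order of the frequency. At that scale terms of the Laplacian that are invisible to the geodesic flow can act, as is known on Zoll surfaces \cite{MR}.

One usually expects unstable undamped rays to produce a decay better than logarithmic (see \cite[Section 1]{AL}). Our last result shows that this is false, and that Theorem \ref{t:classical} does not extend to the undamped sets of higher dimensional manifolds.

\begin{theorem}\label{t:four}
There are a closed three-manifold $N$, a real analytic metric on $M=N\times(\R/2\pi\Z)_y$, and $\delta_0>0$ with the following properties. Let $b=b(y)\ge0$ be continuous, and positive for $\delta_0\le|y|\le\pi$. Then the set of geodesics avoiding $\omega_b$ during a time $t$ has measure $O(e^{-ct})$, and $\Surv(t)=O(e^{-c\sqrt t})$. However:
\begin{itemize}
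\item if $b\le C|y|^{2\gamma}$, there is no decay at rate $t^{-\alpha'}$ with $\alpha'>1/\gamma$;
\item if $b=0$ near $y=0$, then $\|P_\lambda^{-1}\|\ge e^{c\lambda}$ along a sequence $\lambda\to\infty$, and there is no decay at a rate $o(1/\log t)$.
\end{itemize}
\end{theorem}

As in \cite{LL}, the proof of Theorem \ref{t:main} combines an anisotropic scaling with a multiplier, which controls everything outside a region of phase space of the size allowed by the uncertainty principle. We have no separation of variables, and the multiplier is built from the Hamiltonian flow of the singularity. The remaining region is treated by showing that the quantized singularity has no rapidly decaying eigenfunction. The normal form follows the method of \cite{Gui,Zel}, and the regularized weights of Section \ref{s:patch} are inspired by Melrose's radial estimates \cite{Mel}.

Section \ref{s:model} proves the key estimate, and Section \ref{s:lemmata} reduces the Laplacian to the model studied there. Theorems \ref{t:main}, \ref{t:lower}, \ref{t:classical} and \ref{t:four} are proved in Sections \ref{s:main}, \ref{s:lower}, \ref{s:classical} and \ref{s:four}. The facts (T1)--(T5) of pseudodifferential calculus that we use are listed in the appendix.

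\section{A sharp estimate for a degenerate Hamiltonian on the line}\label{s:model}
\subsection{Statement}
From now on $\gamma<\infty$; the case $\gamma=\infty$ is recovered at the end of each proof. We write $a^w$ for the Weyl quantization with parameter $h$, and $\Lambda=(x^2+h^2D_x^2)^{1/2}$. Norms of functions of $(s,x)$ are taken in $L^2([0,L]\times\R)$.

Fix $\nu\ge1$ and $\kappa>0$, and put $d=1+\nu+\kappa$. Give $x$ the weight $1$ and $\xi$ the weight $\nu$, and define $(\varrho,\theta)$ by
$$x=\varrho\cos\theta,\qquad \xi=\varrho^\nu\sin\theta .$$
Let $R$ be a rotation, equal to $\pm I$ if $\nu>1$. Let $p_0=\varrho^d\varpi(\theta)$ be a real $R$-invariant polynomial of weight $d$, whose quadratic part is $0$ or $\pm\xi^2$. A \emph{model Hamiltonian} is a real smooth function $q(s,z)$ such that:
\begin{itemize}
\item $q(s+L,Rz)=q(s,z)$;
\item the Taylor series of $q-p_0$ at $z=0$ contains only terms of weight $>d$;
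\item $q$ equals the quadratic part of $p_0$ for large $|z|$.
\end{itemize}
Its Hamilton field is
\begin{equation}\label{field}
H_q=\frac{\varrho^\kappa}{\cos^2\theta+\nu\sin^2\theta}\big(\varpi_1\,\varrho\partial_\varrho-\varpi_0\,\partial_\theta\big).
\end{equation}
Here $\varpi_0,\varpi_1$ are bounded, and $\varpi_0\to d\cdot\varpi$, $\varpi_1\to\varpi'$ uniformly as $\varrho\to0$.

The uncertainty principle selects the scale $r=h^{1/(1+\nu)}$. Put $x=rX$, $\xi=r^\nu\Xi$ and $\tau=1+\varrho/r$. In the variables $(X,\Xi)$ the quantization has parameter $1$. By Taylor's formula, $\tilde q=r^{-d}q$ satisfies
\begin{equation}\label{symb}
|\partial_X^i\partial_\Xi^j\tilde q|\le C_{ij}\tau^{d-i-\nu j},\qquad \tilde q\to p_0\ \text{ in }C^\infty_{\rm loc}\ \text{ as }h\to0,
\end{equation}
uniformly in $s$. We write $\tilde v(s,X)=r^{1/2}v(s,rX)$.

We consider two situations, each with its own lifetime $T$. In both we assume $R^6=I$.
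\begin{itemize}
\item[(I)] $\nu>1$, $\kappa\le2\gamma$, and $\varpi$ has at most simple zeros at $\theta=\pm\pi/2$. Here $T=r^{-2\gamma}$.
\item[(II)] $\kappa<2\gamma$, and up to a nonzero factor and a linear symplectic change of variables, $p_0$ is one of
\begin{equation}\label{list}
\xi^2+cx^m\ (\text{not stable}),\quad x\xi^2+cx^k,\quad \xi^3+cx^4,\quad \xi^3+cx^3\xi,\quad \xi^3+cx^5,
\end{equation}
with $c\neq0$ and $m,k\ge3$. Here $T=r^{-\kappa}$.
\end{itemize}
In both situations $r^{2\gamma}\le T^{-1}\le r^\kappa$. In (II), the function $\varpi$ has zeros, and they are all simple.

\begin{proposition}\label{p:model}
Assume (I) or (II), and let $h\to0$ along a sequence. Let $\mathcal R_h$ be unitary operators with $\mathcal R_h^{-1}a^w\mathcal R_h=(a\circ R)^w$. Let $v=v_h$ be bounded in $L^2$ and microlocalized in a compact set of the $z$-plane. Suppose that $v(s+L)=\mathcal R_hv(s)$ and that
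\begin{gather}
(D_s+h^{-1}q^w)v=F_1+\Lambda^\gamma F_2,\qquad \|F_1\|=o(T^{-1}),\quad\|F_2\|=o(T^{-1/2}),\label{eq}\\
\|e^wv\|=o(T^{-1/2})\quad\text{for all }e\in C_c^\infty(\R^2\setminus0).\label{out}
\end{gather}
In situation (I), suppose also that
\begin{equation}\label{wt}
\|\Lambda^\gamma v\|=o(T^{-1/2}).
\end{equation}
Then $\|v\|\to0$.
\end{proposition}

\subsection{The multiplier}
\begin{lemma}\label{l:escape}
Assume (I) or (II), and let $n>0$. There are an $R$-invariant smooth function $G_0(\theta)$ and constants $c,C,\delta>0$ such that, whenever $f(\varrho)>0$ satisfies $0\le\varrho f'\le nf$,
$$H_q(fG_0)\ge c\,\varrho^{\kappa+1}f'-C\varrho^\kappa f\,\mathbf 1_{\mathcal D}.$$
Here $\mathcal D=\{\varrho\ge\delta\}$ in (II), and $\mathcal D=\{\varrho\ge\delta\}\cup\{|x|\ge\delta\varrho\}$ in (I).
\end{lemma}

\begin{proof}
Let $\Omega$ be the whole circle in (II), and the union of two small closed arcs centred at $\pm\pi/2$ in (I). We look for $G_0$ such that, on $\Omega$,
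\begin{equation}\label{G0}
G_0'=0\ \text{near the zeros of }\varpi,\qquad \varpi G_0'\le0,\qquad n\varpi'G_0-d\,\varpi G_0'>0 .
\end{equation}
Near each zero of $\varpi$ in $\Omega$, set $G_0=\operatorname{sign}\varpi'$.

In (II), let $\theta_1<\theta_2$ be consecutive zeros, with $\varpi>0$ between them, say. Choose $[\theta_1',\theta_2']\subset(\theta_1,\theta_2)$ such that $\varpi'>0$ on $[\theta_1,\theta_1']$ and $\varpi'<0$ on $[\theta_2',\theta_2]$, and let $\theta_0$ be its midpoint. On $[\theta_1',\theta_2']$, put
$$G_0=-\eta\sinh\big(B(\theta-\theta_0)\big),$$
with $B$ so large that $Bd\,\varpi>n|\varpi'|$ there, and then $\eta>0$ so small that $|G_0|<1$. Extend $G_0$ to a nonincreasing function equal to $1$ near $\theta_1$ and to $-1$ near $\theta_2$. Then \eqref{G0} holds. The case $\varpi<0$ is symmetric.

In (I), use the constant value on an arc centred at a zero, and the $\sinh$ formula on an arc without zeros. Extend $G_0$ arbitrarily outside $\Omega$. The conditions \eqref{G0} are convex, so in both situations we may average over the powers of $R$.

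For $\theta\in\Omega$ and small $\varrho$ we have $\varpi_0G_0'\le0$, and therefore
$$\varpi_1G_0\,\varrho f'-\varpi_0G_0'f\ge\big(\varpi_1G_0-n^{-1}\varpi_0G_0'\big)\varrho f'\ge c\,\varrho f'.$$
By \eqref{field} this is the claim outside $\mathcal D$. On $\mathcal D$ all the terms are $O(\varrho^\kappa f)$.
\end{proof}

\subsection{Absence of bound states}
\begin{lemma}\label{l:nobound}
Let $p_0$ be one of the polynomials \eqref{list}, quantized with parameter $1$. If $E\in\R$, $\phi\in\mathscr S(\R)$ and $p_0^w\phi=E\phi$, then $\phi=0$.
\end{lemma}

\begin{proof}
Since $\phi$ is an eigenfunction, the commutators of $p_0^w$ with $x$ and with $D$ have zero expectation in $\phi$. That is,
$$\langle(\partial_\xi p_0)^w\phi,\phi\rangle=\langle(\partial_xp_0)^w\phi,\phi\rangle=0 .$$
The first identity settles $\xi^3+cx^4$ and $\xi^3+cx^5$. The second settles $x\xi^2+cx^k$ when $k$ is odd and $c>0$.

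In the other cases, let $l$ be the degree of $p_0$ in $\xi$. On one of the half-lines $\pm x>0$, the polynomial $p_0(x,\cdot)$ has $l$ distinct real roots. On that half-line, $U=(|x|^{-j\nu}D^j\phi)_{0\le j<l}$ satisfies
$$DU=\big(|x|^\nu B+O(|x|^{-1})\big)U\qquad(|x|\ge1),$$
where $B$ is a constant companion matrix with distinct real eigenvalues. The eigenvalue $E$ and the ordering terms of the Weyl quantization contribute only to the $O(|x|^{-1})$ term. In a Hermitian norm for which $B$ is selfadjoint we get $\big|\frac{d}{dx}|U|^2\big|\le C|U|^2/|x|$. Since $U$ decays rapidly, it vanishes.

This ends the proof unless the differential equation has a singular point, which happens only for $x\xi^2+cx^k$. In that case $\phi$ vanishes on a half-line, so $\phi(0)=0$, and $(x\phi')'=(cx^k-E)\phi$. Integrating from $0$ gives $|\phi'(x)|\le C\sup_{|y|\le|x|}|\phi(y)|$ on bounded intervals, whence $\phi=0$.
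\end{proof}

\subsection{Proof of Proposition \ref{p:model}}\label{s:patch}
Let $\mu_s$ be the Husimi measure of $\tilde v(s)$, defined in (T2), and let $\mu=\int_0^L\mu_s\,ds$. Its total mass is bounded. By the compact microlocalization, the region $\varrho\ge C$ contributes $O(h^\infty)$ to every moment of $\mu$. By \eqref{out} and (T2),
\begin{equation}\label{outmu}
\int_{\varrho\ge\delta}\varrho^\kappa\,d\mu=o(T^{-1})\quad\text{for each }\delta>0 .
\end{equation}

\paragraph{The commutator estimate.}
Let $0<f\le1$ satisfy $0\le\varrho f'\le nf$ and $|(\varrho\partial_\varrho)^jf|\le C_jf$. Put
$$G=\chi_0(\varrho/r)f(\varrho)G_0(\theta),$$
where $\chi_0=0$ near $0$ and $\chi_0=1$ on $[1,\infty)$. Then $f(r\tau)$ is an order function in $(X,\Xi)$, and
$$|\partial_X^i\partial_\Xi^jG|\le C_{ij}f(r\tau)\,\tau^{-i-\nu j}.$$
The constants here and below depend on $f$ only through $n$ and the $C_j$.

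The operator $G^w$ commutes with $D_s$ and $\mathcal R_h$. Hence \eqref{eq} gives
$$\big|\langle \tfrac ih[q^w,G^w]v,v\rangle\big|\le2\|F_1\|\|G^wv\|+2\|F_2\|\|\Lambda^\gamma G^wv\|.$$
By (T1) and (T3), $\|\Lambda^\gamma G^wv\|\le C\|\Lambda^\gamma v\|+Cr^\gamma\|v\|$, and we know that $r^\gamma\le T^{-1/2}$. On the other hand, \eqref{symb}, (T1) and (T2) give
$$\langle\tfrac ih[q^w,G^w]v,v\rangle=\int_0^L\!\!\int H_qG\,d\mu_s\,ds+O\Big(r^\kappa\int\tau^{\kappa-2}f(r\tau)\,d\mu\Big).$$
The contribution of $\{\tau\le2\}$ to the main term can be put in the remainder. On $\{\tau\ge2\}$ we apply Lemma \ref{l:escape} and \eqref{outmu}. Dividing by $r^\kappa\ge T^{-1}$, we obtain
\begin{equation}\label{basic}
\int_{\tau\ge2}\tau^\kappa\,\varrho f'(\varrho)\,d\mu\le C\int\tau^{\kappa-2}f(r\tau)\,d\mu+CJ+o(1)\big(1+T^{1/2}\|\Lambda^\gamma v\|\big).
\end{equation}
Here $J=0$ in (II). In (I), $J=\int\langle X\rangle^{2\gamma}d\mu$, which accounts for the region $|x|\ge\delta\varrho$ because $\kappa\le2\gamma$. This quantity is bounded, by \eqref{wt}.

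\paragraph{The bound \eqref{wt} also holds in (II).}
Take $f=\varrho^\beta/(1+\varrho^\beta)$ with $\beta=2\gamma-\kappa>0$, and put $Y=T\int(r\tau)^{2\gamma}d\mu$. The left side of \eqref{basic} is at least $cY-o(1)$, since $Tr^{2\gamma}\to0$.

The first integral on the right is at most $T\int(r\tau)^{2\gamma}\tau^{-2}d\mu$. The part where $\tau$ is large is absorbed in $Y$, and the rest is $O(Tr^{2\gamma})$. Finally $T\|\Lambda^\gamma v\|^2\le CY+o(1)$, by (T2) and (T3). Hence $Y\le o(1)(1+Y^{1/2})$, and \eqref{wt} follows.

\paragraph{Moments.}
Let $\eps=\frac12\min(\kappa,1)$, $n\ge1$ and $K\ge1$, and take
$$f=\Big(\frac{(\varrho/r)^\eps}{(\varrho/r)^\eps+K}\Big)^n,\qquad \mathfrak m_K=\tau^{n\eps}(1+\tau^\eps/K)^{-n-1}.$$
The constants $C_j$ do not depend on $K$. We have $K^n\varrho f'\asymp\mathfrak m_K$ for $\tau\ge2$, and $K^nf(r\tau)\le C\tau^\eps\mathfrak m_K$ everywhere, uniformly in $K$. Multiply \eqref{basic} by $K^n$ and absorb the first integral on the right where $\tau$ is large. This gives
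\begin{equation}\label{mom}
\limsup_{h\to0}\int\tau^\kappa\mathfrak m_K\,d\mu\le C_n\big(1+K^n\limsup_{h\to0}J\big).
\end{equation}
With $n=K=1$ we see that $\int\tau^{\kappa/2}d\mu$ is bounded. By (T2), if $\Pi_l$ is the projector on the first $l$ Hermite functions of $X$, then
\begin{equation}\label{tight}
\lim_{l\to\infty}\ \limsup_{h\to0}\|(1-\Pi_l)\tilde v\|=0 .
\end{equation}

\paragraph{Conclusion in (I).}
By \eqref{wt}, $\||X|^\gamma\tilde v\|\to0$. Functions vanishing near $X=0$ are dense in $L^2(\R)$, so $\|\Pi_l\tilde v\|\to0$ for each $l$. With \eqref{tight}, this gives $\|v\|\to0$.

\paragraph{Conclusion in (II).}
Since $R^6=I$, the function $\tilde v$ is $6L$-periodic up to a constant phase. Write
$$\tilde v=\sum_je^{-iE_js/T}\phi_j(X),$$
where the $E_j$ form an arithmetic progression of step $\pi T/(3L)$. Let $\psi\in\mathscr S(\R)$. Multiply \eqref{eq} by $T=r^{-\kappa}$ and pair it, for each $s$, with $\psi$. The right side has norm $o(1)+o(T^{1/2})r^\gamma=o(1)$ in $L^2_s$. By \eqref{symb} and Parseval's identity,
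$$\sum_j|\langle\phi_j,(p_0^w-E_j)\psi\rangle|^2\to0 .$$
In particular $\sum_jE_j^2|\langle\phi_j,\psi\rangle|^2$ is bounded. All the $|E_j|$ except at most one exceed $cT$, and $T\to\infty$.

Suppose that $\|v\|\not\to0$. By \eqref{tight}, along a subsequence there is an index $j=j(h)$ with $E_j\to E\in\R$ and $\phi_j\to\phi\ne0$ in $L^2$. Then $p_0^w\phi=E\phi$. In \eqref{mom} we have $J=0$, so Fatou's lemma and the limit $K\to\infty$ show that the Husimi measure of $\phi$ integrates $\tau^{\kappa+n\eps}$ for every $n$. Thus $\phi\in\mathscr S(\R)$, which contradicts Lemma \ref{l:nobound}. \qed

\section{Two lemmata near the geodesic}\label{s:lemmata}
\subsection{Factorization and normal form}
In Fermi coordinates, $g=a(s,y)^2ds^2+dy^2$ with $a=1+O(y^2)$. Functions on a tube around $\Gamma$ satisfy $u(s+L,y)=u(s,\varsigma y)$, where $\varsigma=-1$ if $\Gamma$ is one-sided and $\varsigma=1$ otherwise. Put $h=1/\lambda$ and
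$$\tilde u=e^{-is/h}a^{1/2}u,\qquad \mathcal P=e^{-is/h}a^{1/2}(-h^2\Delta-1)a^{-1/2}e^{is/h}.$$
We tacitly cut off $\tilde u$ to the tube. The operator $\mathcal P$ is symmetric. Near the orbit $\{\sigma=y=\eta=0\}$, its Weyl symbol is
$$a^{-2}(1+\sigma)^2+\eta^2-1+O(h^2)=w^2(\sigma+H)+O(h^2),\qquad H=1-a\sqrt{1-\eta^2},$$
with $w>0$ smooth. The geodesics near this orbit, parametrized by $s$, are the trajectories of $H$. We extend $H$ so that it equals its quadratic part for large $|(y,\eta)|$, preserving its twisted periodicity.

Let $\chi(\sigma,y,\eta)$ be an even cutoff with small support, equal to $1$ near $0$. The Weyl calculus gives
\begin{equation}\label{fact}
(hD_s+H^w)(w\chi)^w=(\chi/w)^w\mathcal P+he^w+O_{\mathcal L(L^2)}(h^2),
\end{equation}
where $e$ is compactly supported in $(\sigma,y,\eta)$ and vanishes near the orbit. Indeed, where $\chi=1$, the terms of order $h$ on both sides equal $\frac h{2i}\{\sigma+H,w\}$.

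\begin{lemma}\label{l:normal}
Assume that $\Gamma$ is not hyperbolic. There are a rotation $R$ and an $R$-invariant formal series $p$, of type $\mathsf A$, $\mathsf D$, $\mathsf E$ or $\mathsf O$, with the following property. For each $N$ there are symplectomorphisms $\Psi_s$ of $\R^2$, fixing $0$ and linear outside a compact set, which transform $H$ into a Hamiltonian
$$q(s,z)=p(z)+O(|z|^N),\qquad q(s+L,Rz)=q(s,z).$$
They are quantized by unitary operators $U(s)$ on $L^2(\R)$ such that
\begin{equation}\label{conj}
U(D_s+h^{-1}H^w)U^{-1}=D_s+h^{-1}q^w+O_{\mathcal L(L^2)}(h).
\end{equation}
Under $U$, the condition $v_0(s+L,y)=v_0(s,\varsigma y)$ becomes $v(s+L)=\mathcal Rv(s)$, where $\mathcal R$ is a metaplectic quantization of $R$ whose phase does not depend on $h$.

Moreover $R=\pm I$ in type $\mathsf A$, $R^3=I$ in type $\mathsf D$ with $k=3$, and $R=I$ in the other cases of types $\mathsf D$ and $\mathsf E$.
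\end{lemma}

\begin{proof}
The linear Poincar\'e map is conjugate in $SL_2(\R)$ to a rotation or to plus or minus a shear. Floquet's linear change of variables therefore reduces the quadratic part of $H$ to $p_2=0$, or to $p_2=\pm\xi^2$ with $R=\pm I$. It is quantized exactly by metaplectic operators.

Suppose that the terms of degree $<j$ are independent of $s$, where $j\ge3$. Let $Q(s,z)$ be a form of degree $j$ with $Q(s+L,Rz)=Q(s,z)$. The time-one flow of $Q$, multiplied by a radial cutoff, changes the term of degree $j$ by $\pm(\partial_s+H_{p_2})Q$ and does not affect the lower terms.

On such forms, the kernel of $\partial_s$ consists of the $R$-invariant forms independent of $s$, and $\partial_s$ is invertible on the complementary Fourier modes. The operator $H_{p_2}$ is nilpotent and commutes with $\partial_s$. So the term of degree $j$ can be made $R$-invariant and independent of $s$.

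We next use changes of variables independent of $s$. If $p_2=\pm\xi^2$, then $H_{p_2}Q=\pm2\xi\,\partial_xQ$. Hence all the higher terms divisible by $\xi$ can be removed, respecting parity if $R=-I$. This gives type $\mathsf A$.

If $p_2=0$ and the cubic part vanishes, we have type $\mathsf O$. A nonzero invariant cubic requires either $R=I$, or $R$ of order three. In the latter case the cubic is $\operatorname{Re}(c(x+i\xi)^3)$, which has no multiple factor. If $R=I$ and the cubic has a multiple factor, a linear symplectic map turns it into $c_0x\xi^2$ or $c_0\xi^3$. In the first case, the shears $\xi\mapsto\xi+c_jx^{j-1}$ with $j\ge3$ remove the monomials $x^j\xi$ one after the other.

For given $N$ only finitely many steps are needed. Each nonlinear one is quantized by $\exp(iQ^w/h)$, with $Q$ real and compactly supported in $z$. Then \eqref{conj} follows from (T4).
\end{proof}

We now choose the weights.
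\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|l|l}
\text{type}&\nu&\kappa\\\hline
\mathsf A&\min(1+2\gamma,\ m/2)&\nu-1\\
\mathsf D&\max\big(1,\ \min(2\gamma,\ (k-1)/2)\big)&\nu\\
\mathsf E_6,\ \mathsf E_7,\ \mathsf E_8,\ \mathsf E_*&\max\big(1,\ \min(\gamma+\frac12,\ \nu_0)\big),\quad\nu_0=\frac43,\ \frac32,\ \frac53,\ 2&2\nu-1\\
\mathsf O&1&2
\end{array}
\]
Fix $N>d+2\gamma$. Inspection of the monomials shows that $q$ is a model Hamiltonian, with $p_0$ the part of $p$ of weight $d$. Comparing the two tables gives
\begin{equation}\label{alpha}
\alpha=\max\Big(1,\ \frac{1+\nu}{2\gamma}\Big)\ \text{ in the stable case},\qquad \alpha=\frac{1+\nu}{\min(\kappa,2\gamma)}\ \text{ otherwise}.
\end{equation}
When $\alpha>1$, exactly one of the following holds.
\begin{itemize}
\item[(0)] $\nu=1$ and $2\gamma\le\kappa$. Then $\alpha=1/\gamma$.
\item[(I)] $\nu>1$, and either $\kappa=2\gamma$ or we are in the stable case. Then $p_0$ contains $\xi^2$, $x\xi^2$ or $\xi^3$, so situation (I) of Section \ref{s:model} holds.
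\item[(II)] $\kappa<2\gamma$ and we are not in the stable case. Then $p_0$ belongs to the list \eqref{list}, so situation (II) holds. For $k=3$, note that a real cubic without multiple factors is symplectically equivalent to a multiple of $x\xi^2+cx^3$.
\end{itemize}
In (I) and (II) we have $T=h^{-1/\alpha}$, and in particular $h=o(T^{-1})$.

\subsection{Averaging the damping}
The damping controls only the position $y$, whereas \eqref{wt} involves the momentum as well. The next lemma supplies what is missing.

\begin{lemma}\label{l:average}
Let $0<\delta<1/2$. Let $v_0$ be bounded in $L^2$, twisted periodic, and microlocalized in a small enough ball around $0$ in the $(y,\eta)$-plane. Put $F_0=(D_s+h^{-1}H^w)v_0$. Then
$$\|\Lambda^\gamma v_0\|\le C\big(\||y|^\gamma v_0\|+\|F_0\|+h^{\delta\gamma}\big).$$
\end{lemma}

\begin{proof}
Let $W(y)$ be a bounded smooth positive function equal to $(h^{2\delta}+y^2)^{\gamma/2}$ for $|y|\le1$. Let $\mathcal V(s,s')$ be the unitary propagator of $H^w$. Duhamel's formula gives
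$$\|W\mathcal V(s,s')v_0(s')\|\le\|Wv_0(s)\|+C\|F_0\|\qquad\text{for }|s-s'|\le1 .$$
By (T4), the operator $\int_{s'}^{s'+1}\mathcal V^*W^2\mathcal V\,ds$ has its symbol in $S_\delta(\mathfrak m)$, where $\mathfrak m=(h^{2\delta}+|z|^2)^\gamma$. Its principal part is $\int_{s'}^{s'+1}W(y(s))^2ds$, where $y(s)$ is the trajectory issued from $z$ at time $s'$.

Now $y(s)$ is the Jacobi field with initial data $z$, up to $O(|z|^2)$. Hence
\begin{equation}\label{jacobi}
\int_{s'}^{s'+1}|y(s)|^{2\gamma}ds\ge c|z|^{2\gamma}\quad\text{for small }z .
\end{equation}
The symbol is thus elliptic in $S_\delta(\mathfrak m)$ on a small ball. Apply G{\aa}rding's inequality to $v_0(s')$ and integrate in $s'$.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:main}
In case (0), the result is the theorem of Burq and Zuily \cite{BZ2} recalled in the introduction: under (H1)--(H3), decay at rate $t^{-1/\gamma}$ holds for any metric.

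In cases (I) and (II), suppose that the estimate of Proposition \ref{p:BT} fails. Then, along a sequence $h\to0$,
$$(-h^2\Delta-1+ihb)u=hf_0,\qquad\|u\|=1,\qquad\|f_0\|=o(T^{-1}).$$
Pairing with $u$ and taking imaginary parts gives
\begin{equation}\label{diss}
\|b^{1/2}u\|=o(T^{-1/2}),\qquad\text{and so}\qquad h^{-1}\|(h^2\Delta+1)u\|=o(T^{-1/2}).
\end{equation}
By (H3) and (T5),
\begin{equation}\label{gcc}
\|e^wu\|=o(T^{-1/2})\quad\text{if $e$ vanishes near the two lifts of $\Gamma$ to }S^*M .
\end{equation}
Hence one of the two lifts carries a fixed part of the mass of $u$. Complex conjugation exchanges them and changes the sign of $ib$, which plays no role below. So we may assume that $v_0=(w\chi)^w\tilde u$ satisfies $\|v_0\|\ge c>0$.

Put $v=Uv_0$. It is microlocalized in a compact set, and $v(s+L)=e^{-iL/h}\mathcal Rv(s)$. We check the other hypotheses of Proposition \ref{p:model}.

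Condition \eqref{out} follows from \eqref{gcc} and Egorov's theorem. By \eqref{fact} and \eqref{conj},
$$(D_s+h^{-1}q^w)v=U(\chi/w)^w\tilde f_0\mp iU(\chi/w)^wb\,\tilde u+Ue^w\tilde u+O_{L^2}(h).$$
The first and last terms are $o(T^{-1})$, and go into $F_1$.

By (H1) and (T3), the operator $b^{1/2}(\chi/w)^wU^{-1}\Lambda^{-\gamma}$ is uniformly bounded, and so is its adjoint. In view of \eqref{diss}, the second term has the form $\Lambda^\gamma F_2$ with $\|F_2\|=o(T^{-1/2})$.

For the third term, write $e=e_1+e_2$, where $e_1$ vanishes for small $|(y,\eta)|$ and $\mathcal P$ is elliptic on the support of $e_2$. Then $\|e_2^w\tilde u\|=O(h)$. By \eqref{gcc},
$$\|\Lambda^{-\gamma}Ue_1^w\tilde u\|\le C\|e_1^w\tilde u\|+O(h^\infty)=o(T^{-1/2}).$$
This proves \eqref{eq}.

In case (I) we also need \eqref{wt}. Choose $\delta$ with $1/(1+\nu)<\delta<1/2$, so that $h^{\delta\gamma}=o(T^{-1/2})$. The operator $(w\chi)^w$ is bounded for the weight $(h+y^2)^{\gamma/2}$. Therefore (H2) and \eqref{diss} give $\||y|^\gamma v_0\|=o(T^{-1/2})$. Also $\|F_0\|=o(T^{-1/2})$, by \eqref{fact}, \eqref{diss} and \eqref{gcc}. Lemma \ref{l:average} and (T3) now yield \eqref{wt}.

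Proposition \ref{p:model} gives $\|v\|\to0$, a contradiction.

Assumption (H2) was not used in case (II). If $\gamma=\infty$ and $\alpha>1$, any large finite value of $\gamma$ puts us in case (II) with the same $\alpha$. This completes the proof. \qed

\section{Proof of Theorem \ref{t:lower}: the quasimodes}\label{s:lower}
Let $\varphi(X)=e^{-X^2/2}$, $\varphi_r(x)=r^{-1/2}\varphi(x/r)$ and $E=0$. By \eqref{symb},
$$h^{-1}\|(q^w-E)\varphi_r\|\le Cr^\kappa .$$

In the stable case with $\kappa<2\gamma$ we make another choice. Truncate $V$ at order $N$, and modify it away from $0$ so that $V\asymp x^m$ on $\R$ and $V=cx^m$ for large $|x|$. Keep it even if $R=-I$. Let $\varphi_r$ be the normalized ground state of $h^2D_x^2+V$, and let $E=E(h)$ be the corresponding eigenvalue of $\pm(h^2D_x^2+V)$. The rescaled operator is $D_X^2+r^{-m}V(rX)$, and its potential is uniformly comparable to $X^m$. So $\varphi$ is bounded in $\mathscr S(\R)$, and $E(h)=O(r^m)$ depends continuously on $h$. In this case
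$$h^{-1}\|(q^w-E)\varphi_r\|\le Ch^{-1}r^N\le Cr^{2\gamma}.$$

In all cases $\mathcal R\varphi_r=e^{i\theta_0}\varphi_r$, with $\theta_0$ independent of $h$. Indeed, either $\nu=1$ and $\varphi_r$ is the ground state of $\Lambda$, or $R=\pm I$ and $\varphi_r$ is even. By continuity, there is a sequence $h\to0$ along which
$$(1-E(h))L/h\in\theta_0+2\pi\Z .$$
Along it, $v=e^{-iEs/h}\varphi_r$ satisfies $v(s+L)=e^{-iL/h}\mathcal Rv(s)$. Hence
$$\tilde u=(\chi/w)^wU^{-1}v$$
defines, after a cutoff to the tube, a function $u$ on $M$.

The function $U^{-1}v$ is microlocalized on the orbit. So $\|u\|\asymp1$, and the term containing $e$ in the adjoint of \eqref{fact} is negligible. By (H1) and (T3),
$$\|bu\|\le C\|\Lambda^{2\gamma}v\|+O(h^\infty)\le Cr^{2\gamma}.$$
The adjoint of \eqref{fact}, together with \eqref{conj} and \eqref{alpha}, gives
$$\lambda^{-1}\|P_\lambda u\|\le C(r^\kappa+r^{2\gamma}+h)\le Ch^{1/\alpha},$$
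where the term $r^\kappa$ is absent in the stable case. Proposition \ref{p:BT} concludes the proof for finite $\gamma$. For $\gamma=\infty$, apply this result with a finite exponent and let it tend to infinity. \qed

\section{Proof of Theorem \ref{t:classical}: the survival probability}\label{s:classical}
Through $\Psi_s$, the $R$-invariant functions $\varrho$ and $G_0$ are defined near a lift of $\Gamma$. We transport them to the other lift by time reversal, changing the sign of $G_0$. Near these lifts, $s$ is comparable to the time, and $\mu_L$ is comparable to $ds\,dx\,d\xi$. Thus $\mu_L\{\varrho\le r\}\asymp r^{1+\nu}$ for small $r$, which is now a free parameter.

\paragraph{Lower bound.}
By \eqref{field}, a trajectory starting in $\{\varrho\le r\}$ stays in $\{\varrho\le2r\}$ for a time $cr^{-\kappa}$.

In the stable case with $\kappa<2\gamma$, the truncation of $p$ satisfies $|p|\asymp\varrho^d$ and $H_qp=O(\varrho^N)$. The trajectory then stays in $\{\varrho\le Cr\}$ for a time $r^{-2\gamma}$.

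In either case $b\le Cr^{2\gamma}$ along it. Choosing $r$ in terms of $t$ and using \eqref{alpha}, we get $\Surv(t)\ge ct^{-\alpha}$.

\paragraph{Upper bound.}
Assume $\alpha>1$, and let $B(t)=1+\int_0^tb\circ\phi_s\,ds$. By (H3) and compactness, almost every trajectory spends a time at most $CB(t)$ outside a given neighbourhood of the lifts of $\Gamma$. In cases (0) and (I), (H2) and \eqref{jacobi} show moreover that the integral of $|z|^{2\gamma}$, over the time spent near the lifts, is at most $CB(t)$.

Define $\Theta=\min(\varrho,\delta)^\ell$, extended by the constant $\delta^\ell$ to $S^*M$, with the following exponent:
\begin{itemize}
\item in case (0), and in case (I) with $\kappa<2\gamma$, take $\ell=2\gamma$;
\item otherwise take $\ell=\kappa+\eps$, with $\eps>0$ small.
\end{itemize}
We claim that
$$\int_0^t\Theta\circ\phi_s\,ds\le CB(t).$$
In case (0) this has just been shown. In the other cases, apply Lemma \ref{l:escape} with $f=\varrho^{\ell-\kappa}$, cut off $fG_0$ to a neighbourhood of the lifts, and integrate along the trajectory. The negative terms are controlled by the two bounds above. In (I) this uses $\ell\ge2\gamma$, which gives $\varrho^\ell\le C|x|^{2\gamma}$ where $|x|\ge\delta\varrho$.

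The trajectories with $B(t)\ge\log^2t$ contribute $O(t^{-\infty})$ to $\Surv(t)$. The others spend at least half of $[0,t]$ in $\{\Theta\le Ct^{-1}\log^2t\}$. By the invariance of $\mu_L$, their measure is at most
$$2\mu_L\{\Theta\le Ct^{-1}\log^2t\}\le C(t^{-1}\log^2t)^{(1+\nu)/\ell}.$$
Let $\eps\to0$ and use \eqref{alpha}. The case $\gamma=\infty$ follows as in Sections \ref{s:main} and \ref{s:lower}. \qed

\section{Proof of Theorem \ref{t:four}: dimension four}\label{s:four}
We place a potential well over a Sol manifold, whose geodesic flow was studied in \cite{BoTa}. The mechanism is reminiscent of Kelmer's eigenstates localized on invariant subtori of quantized toral automorphisms \cite{Kel}.

Choose $\ell>0$ and a lattice of $\R^2$ invariant under $\operatorname{diag}(e^{-\ell},e^{\ell})$. Let $N$ be the quotient of $\R^3$ by this lattice and by $(x_1,x_2,z)\mapsto(e^{-\ell}x_1,e^{\ell}x_2,z+\ell)$. On $M=N\times\R/2\pi\Z$, put
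$$g=dy^2+f_1(y)^2dz^2+f_2(y)^2\big(e^{2z}dx_1^2+e^{-2z}dx_2^2\big),\qquad f_1=2+\cos y,\quad f_2=2+\sin y .$$

\paragraph{Rays.}
Let $Q=e^{-2z}\xi_1^2+e^{2z}\xi_2^2$. Along a unit speed geodesic, lifted to the universal cover, $\xi_1$ and $\xi_2$ are constant, $|\dot Q|\le2Q$, and
$$\dot y^2+f_1^{-2}\zeta^2+f_2^{-2}Q=1,\qquad \dot z=f_1^{-2}\zeta,\qquad \ddot y=f_1'f_1^{-3}\zeta^2+f_2'f_2^{-3}Q .$$
Suppose that $|y|\le2\delta_0$ on a time interval of length one. Then $f_1'=O(\delta_0)$, while $f_2'\ge1/2$. Testing the last equation against a bump function gives $Q=O(\delta_0)$ on this interval. Hence $\ddot y=O(\delta_0)$ and $\dot y=O(\delta_0)$. For small $\delta_0$, it follows that $|\dot z|\ge c$.

If the geodesic stays in $\{|y|\le2\delta_0\}$ on $[0,t]$, then $|z(t)-z(0)|\ge ct$. As $Q$ is bounded, one of $e^{-z}|\xi_1|$ and $e^{z}|\xi_2|$ is $O(e^{-ct})$ at time $0$. The set of such geodesics has measure $O(e^{-ct})$. This proves the first assertion.

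Now cut $[0,t]$ into $\lfloor\sqrt t\rfloor$ equal intervals. Outside a set of measure $O(\sqrt t\,e^{-c\sqrt t})$, a geodesic leaves $\{|y|\le2\delta_0\}$ during each of them. It then accumulates $\int_0^tb\ge c\sqrt t$. Thus $\Surv(t)=O(e^{-c'\sqrt t})$.

\paragraph{Waves.}
For $\omega\in2\pi\ell^{-1}\mathbb N$, the function $u=e^{i\omega z}(f_1f_2^2)^{-1/2}\psi(y)$ satisfies $-\Delta u=\lambda^2u$ as soon as
$$-\psi''+\big(\omega^2f_1^{-2}+W\big)\psi=\lambda^2\psi,$$
where $W$ is a fixed smooth function. The potential $f_1^{-2}$ has a unique minimum, at $y=0$, and it is nondegenerate. For the ground state we have $\lambda\asymp\omega$, and Agmon's estimate gives $\|e^{c\omega y^2}\psi\|\le C\|\psi\|$, with $|y|\le\pi$.

Since $P_\lambda u=i\lambda bu$, we obtain $\|P_\lambda u\|\le C\lambda^{1-\gamma}\|u\|$ if $b\le C|y|^{2\gamma}$, and $\|P_\lambda u\|\le Ce^{-c\lambda}\|u\|$ if $b=0$ near $y=0$. We conclude with Proposition \ref{p:BT} in the first case, and with \cite[Proposition 1.3]{BD} in the second. \qed

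\appendix
\section{Tools from pseudodifferential calculus}
For the following standard facts, see \cite[Chapters 4, 11 and 13]{Zwo}, \cite[Chapter 2]{Ler} and \cite[Appendix E]{DZ}. In (T1) and (T2) the quantization has parameter $1$, $\mathfrak m$ is an order function, and $a\in S(\mathfrak m)$ means that all the derivatives of $a$ are $O(\mathfrak m)$.

\medskip\noindent\textbf{(T1)} If $a\in S(1)$, then $a^w$ is bounded for the norms $\|\langle X\rangle^\gamma\cdot\|$ and $\|\langle D\rangle^\gamma\cdot\|$. Suppose that, for $i+j=3$, the derivatives $\partial_X^i\partial_\Xi^ja$ and $\partial_X^j\partial_\Xi^ia'$ lie in classes whose order functions have product $O(\mathfrak m)$. Then the symbol of $i[a^w,a'^w]$ is $\{a,a'\}$ modulo $S(\mathfrak m)$.

\medskip\noindent\textbf{(T2)} The Husimi measure $\mu_\phi$ of $\phi\in L^2(\R)$ is its Wigner function convolved with $\pi^{-1}e^{-X^2-\Xi^2}$. It is positive, of mass $\|\phi\|^2$. For $a\in S(\mathfrak m)$ one has $|\langle a^w\phi,\phi\rangle|\le C\int\mathfrak m\,d\mu_\phi$. Consequently, if the second derivatives of $a$ are in $S(\mathfrak m)$,
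$$\langle a^w\phi,\phi\rangle=\int a\,d\mu_\phi+O\Big(\int\mathfrak m\,d\mu_\phi\Big).$$
Moreover $\int\langle X\rangle^{2\gamma}d\mu_\phi\asymp\|\langle X\rangle^\gamma\phi\|^2$, and similarly in $\Xi$. In particular, a moment of positive order controls a positive power of the harmonic oscillator, and $\phi\in\mathscr S(\R)$ if all the moments are finite.

\medskip\noindent\textbf{(T3)} One has $\Lambda\ge h^{1/2}$, and for $\ell>0$,
$$\|\Lambda^\ell\phi\|\asymp\||x|^\ell\phi\|+\||hD|^\ell\phi\| .$$
The operators $U^{\pm1}$, and the $h$-quantizations of symbols bounded with all their derivatives, are uniformly bounded for this norm. For integer $\ell$, commute them with $x$ and $hD$, using $\Psi_s(0)=0$. The general case follows by interpolation.

\medskip\noindent\textbf{(T4)} Let $Q$ and $a$ be sums of a quadratic form and a function in $C_c^\infty$, with $Q$ real. Conjugation by the propagator of $Q^w$, over a bounded time, transforms $a^w$ into the quantization of the transported symbol, with an error $O(h^2)$ in operator norm.

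Let $\delta<1/2$ and $\mathfrak m=(h^{2\delta}+|z|^2)^\gamma$, and let $S_\delta(\mathfrak m)$ be the class defined by $|\partial^\beta a|\le C_\beta h^{-\delta|\beta|}\mathfrak m$. If the flow of $Q$ fixes $0$, the conjugation preserves this class and transports symbols modulo $h^{1-2\delta}S_\delta(\mathfrak m)$.

\medskip\noindent\textbf{(T5)} Let $e$ be a symbol of order $0$ on $T^*M$. If every geodesic issued from $\operatorname{supp}e\cap S^*M$ meets $\omega_b$, then ellipticity and propagation of singularities give
$$\|e^wu\|\le C\big(\|b^{1/2}u\|+h^{-1}\|(h^2\Delta+1)u\|+h\|u\|\big).$$

\end{document}
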